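\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\Dt}{\mathcal D}
\newcommand{\ee}{\mathbf e}
\newcommand{\di}{\operatorname{div}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\tz}{\tilde z}
\newcommand{\tx}{\tilde x}
\newcommand{\hh}{\tilde h}

\title{Interface evolution: regularity of weak water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider distributional solutions of the Euler equations describing an
irrotational fluid below a periodic graph, in any dimension and without surface
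tension. The velocity is only assumed to have finite energy. We prove that if
the surface is uniformly $C^1$, of any size, then the velocity is H\"older
continuous with every exponent below $1/2$, with a bound that does not depend on
its initial value. A similar statement holds for Lipschitz surfaces of small
slope, where the scaling exponent $1/2$ cannot be exceeded. It follows that the
pressure is continuous across the interface and has the Rayleigh--Taylor sign,
that energy is conserved, and that smooth solutions are unique among these weak
solutions. No trace of the velocity or the pressure and no energy inequality is
assumed. In particular, there is no Onsager threshold in this class, and the
velocity of a water wave cannot blow up while its slope stays equicontinuous.
\end{abstract}

\section{Introduction}

Let $d\ge1$, $g\in\R$, $z=(x,y)\in\R^d\times\R$ and $\ee=(0,1)$. All unknowns are
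$\mathbb Z^d$-periodic in $x$. A fluid of unit density occupies
$$\Omega(t)=\{y<\eta(x,t)\},\qquad \Gamma(t)=\partial\Omega(t),$$
with vacuum above it. If $\chi$ is the characteristic function of $\Omega(t)$,
then the velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{euler}
\chi_t+\di(\chi u)=0,\qquad
(\chi u)_t+\di(\chi u\otimes u)+\nabla p=-g\chi\ee .
\end{equation}
We write vectors as $c=(c',c_y)$, we put $v=u_y$ for the vertical component of
$u$, and we call $h=\eta(x,t)-y$ the depth of $z$.

By a \emph{weak solution} on $[0,T]$ we mean the following. The function $\eta$
is continuous, and is Lipschitz in $x$ uniformly in $t$. For almost every $t$ the
field $u$ has zero divergence and zero curl in the open set $\Omega(t)$, and its
$L^2$ norm over one period is bounded independently of $t$. Finally,
\eqref{euler} holds in distributions on $\T^d\times\R\times(0,T)$ for some
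distribution $p$. In the vacuum $p$ depends only on $t$, and we normalize it to
be zero there. No boundary condition is imposed. In fact a field of this kind
need not have a trace on $\Gamma(t)$ as a function.

C\'ordoba, C\'ordoba and Gancedo \cite{CCG} adopt this point of view for
smooth interfaces and smooth velocities. They deduce the continuity of the
pressure from \eqref{euler}, and then prove local existence in Sobolev spaces
under the Rayleigh--Taylor condition. We ask what \eqref{euler} implies when
nothing is known about the regularity of $u$. Our only hypothesis is one of the
following two.
\begin{itemize}
\item[(A)] $|\nabla_x\eta(x,t)-\nabla_x\eta(\tx,t)|\le\omega(|x-\tx|)$ for all
$x,\tx,t$, where $\omega$ is an arbitrary modulus of continuity.
\item[(B)] $|\nabla_x\eta|\le\delta_0$ almost everywhere.
\end{itemize}

\begin{thm}\label{main}
Let $\frac14\le\al<\frac12$. There is $\delta_0=\delta_0(d,\al)>0$ such that for
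every weak solution satisfying {\rm(A)} or {\rm(B)}, after a modification on a
null set of times, $u$ is continuous up to the boundary and
$$\sup_{0\le t\le T}\|u(t)\|_{C^\al(\overline{\Omega(t)})}\le C .$$
The constant depends only on $d,\al,g,T$ and, in case {\rm(A)}, on $\omega$.
\end{thm}

\begin{thm}\label{second}
Under the same hypotheses the following statements hold.
\begin{itemize}
\item[(i)] The pressure is a function, and $|p|\le Ch^{2\al}$ for $0<h\le1$. If
$g\ge0$ then $p\ge0$, and if $g>0$ then $p>0$ in $\Omega(t)$, for almost every $t$.
\item[(ii)] The energy $\frac12\int_{\Omega(t)}|u|^2+\frac g2\int_{\T^d}\eta^2$,
computed over one period, is constant on $[0,T]$.
\item[(iii)] Suppose that a solution $(\bar\eta,\bar u,\bar p)$, smooth up to the
boundary and with $-\partial_y\bar p>0$ on its free surface, has the same values
at $t=0$. Then the two solutions coincide for as long as both are defined.
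\end{itemize}
\end{thm}

For $g>0$ the sign condition in (iii) is automatic \cite{Wu1,Wu2}. The exponent
$1/2$ is dictated by scaling. If $(\eta,u)$ is a Stokes wave of small slope, then
$(n^{-1}\eta(nx,\sqrt n\,t),\,n^{-1/2}u(nz,\sqrt n\,t))$ has the same slope, and
its $C^\al$ seminorm is a constant times $n^{\al-1/2}$. So under (B) no such
estimate holds with $\al>1/2$.

Two consequences concern the Cauchy problem. If a classical solution on $[0,T)$
keeps an equicontinuous slope, then its velocity stays bounded in $C^\al$ and no
energy is lost at time $T$, whether or not $T$ is a singular time. And if the
initial velocity fails to be $C^\al$ for some $\al<1/2$, then there is no weak
solution satisfying (A) on any time interval.

Local well-posedness for large data goes back to Wu \cite{Wu1,Wu2}. Its
regularity threshold has been lowered in \cite{ABZ,AIT,IPT}, among many other
works. The continuation criteria of \cite{dP,IPTT} ask for control of both the
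surface and the velocity. The uniqueness theorem of Ifrim, Pineau, Tataru and
Taylor \cite{IPTT}, which allows vorticity, works at the level of Lipschitz
velocities and $C^{1,1/2}$ surfaces. There the norm
$\|u\|_{C^{1/2}}+\|\Gamma\|_{\rm Lip}$ is singled out as the scale invariant
control parameter. Theorem \ref{main} says that, for irrotational flows and
up to an arbitrarily small loss, the surface controls the first term.

The closest earlier estimate that we know is due to Alazard and Zuily \cite{AZ}.
From virial identities for regular solutions they bound a time average of a
weighted $L^2$ norm of $u|_\Gamma$ by the height and the energy. A localized
form of their first identity is one of our tools. For general weak solutions of
the Euler equations, energy is conserved above the exponent $1/3$ \cite{CET} and
may be lost below it \cite{Is}. Uniqueness fails for vortex sheet data \cite{Sz},
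while dissipation on hypersurfaces is excluded for bounded solutions with traces
\cite{DIN}. Weak formulations of \emph{steady} water waves are studied in
\cite{ST,VZ}. For two fluids, rough vortex sheets with a nondegenerate density
are analytic \cite{KL,Wu3}, because that problem is elliptic in space-time. The
one fluid problem is dispersive and reversible, and we know of no earlier
regularity theorem for its finite energy solutions.

The mechanism is that kinetic energy at a small scale must bend the surface at
that scale, unless the local acceleration is very large. The acceleration in turn
is quadratic in the velocity. In section 2 we extract from \eqref{euler} two
equations that do not contain the pressure. After the preliminary estimates of
section 3, we build in section 4 a regularized flow whose acceleration can be
estimated using only finite energy. Section 5 proves a virial inequality in a
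frame moving with that flow. Section 6 sums it over scales and proves the
H\"older bound, and section 7 completes both theorems.

We do not prove that (A) or (B) is propagated in time. We also leave open the
endpoint $\al=1/2$, Lipschitz surfaces of large slope, overturning interfaces
and the case of two fluids.

\section{The evolution equation}

Since $u$ is square integrable, $u=\nabla\phi$ with $\phi$ harmonic and periodic,
and $u$ decays exponentially as $y\to-\infty$. Let $\psi(x,t)=\phi(x,\eta(x,t),t)$.
It is bounded in $H^{1/2}(\T^d)$ once we impose $\int_{\T^d}\psi=0$.

Put $S(w)=w_yw-\frac12|w|^2\ee$. This field has zero divergence whenever $w$ is
the gradient of a harmonic function. For a constant vector $c$ and a compactly
supported Lipschitz function $f$ on $\R^d$, define
\begin{equation}\label{fluxes}
\langle\N_c,f\rangle=\int_\Omega(u-c)\cdot\nabla F,\qquad
\langle\B_c,f\rangle=\int_\Omega S(u-c)\cdot\nabla F,
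\end{equation}
where $F$ is any compactly supported Lipschitz function with $F(x,\eta(x))=f(x)$.
The choice of $F$ is irrelevant. Indeed, if $F$ vanishes on $\Gamma$ then
$|F|\le Ch$, so we can cut $F$ off near $\Gamma$ keeping its gradient bounded, and
use dominated convergence. The first pairing extends to $f\in H^{1/2}$ and
$F\in H^1$.

\begin{prop}\label{eqs}
The mean of $\eta$ is constant, and we take it to be zero. For every constant $c$,
in the sense of distributions,
\begin{align}
\eta_t+c'\cdot\nabla_x\eta-c_y&=\N_c,\label{kin}\\
\psi_t-c_y\eta_t+c'\cdot\nabla_x(\psi-c'\cdot x-c_y\eta)+\tfrac12|c|^2+g\eta&=\B_c .
\label{dyn}
\end{align}
\end{prop}

Proof: Let $H(y)$ be smooth, equal to $0$ for very negative $y$ and to $1$ for
$y\ge\min\eta-1$. Testing the first equation in \eqref{euler} with $f(x,t)H(y)$
gives \eqref{kin} for $c=0$. The mean of $\eta$ is constant because $v$ has zero
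mean on horizontal planes. The same test in the vertical momentum equation gives
$$\partial_t\!\int\chi vH\,dy+\di_x\!\int\chi u'vH\,dy-\int(v^2+p)H'\,dy
+g\!\int\chi H\,dy=0 .$$
Near the support of $H'$ we have $p=-\phi_t-\frac12|u|^2-gy+\kappa(t)$ for a
distribution $\kappa$. Moreover $\int\chi vH\,dy=\psi-\int\phi H'\,dy$ and
$\int(\chi H+yH')\,dy=\eta$. The terms with $\phi_t$ cancel, and we obtain
$\psi_t+g\eta-\kappa=\B_0$. Since $v^2-|u'|^2$ has zero mean on horizontal planes,
so does $\B_0$. Hence $\kappa=0$.

For general $c$, \eqref{kin} is immediate. With $w=u-c$ we have
$$S(u)=S(w)+\big(c_yu-\tfrac12|c|^2\ee\big)+\big(w_yc',\,-c'\cdot w'\big).$$
The flux of the second term through $\Gamma$ is $c_y\eta_t-\frac12|c|^2$. The flux
of the third is $-c'\cdot\nabla_x(\psi-c'\cdot x-c_y\eta)$. This is an integration
by parts if $\phi$ is any smooth function, and it extends to $\phi\in H^1_{loc}$
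by density. q.e.d.

\medskip
By \eqref{fluxes}, $\eta_t$ is bounded in $H^{-1/2}$ and $\psi_t$ is bounded in
$W^{-1,1}$. So $\psi$ has a representative that is weakly continuous from $[0,T]$
to $H^{1/2}$, and we let $\phi(t)$ be its finite energy harmonic extension for
every $t$. By weak compactness and uniqueness of that extension, $\phi$ and its
space derivatives are continuous in $(z,t)$ inside the fluid, and
$\int|u(t)|^2\le E_0$ over one period for every $t$.

We shall differentiate in time expressions such as $\int b\,\eta\psi\,dx$, with $b$
smooth. The product rule is valid, with $\eta_t$ acting on a function in $H^{1/2}$
and $\psi_t$ on a Lipschitz function. To see this, mollify $\eta$ and $\psi$ in $x$.
The mollifications of $\psi$ converge in $H^{1/2}$, and those of $\nabla_x\eta$
converge boundedly almost everywhere, which is enough in \eqref{fluxes}.

\section{Preliminary estimates}

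We fix
$$\gamma=\al+\tfrac12,\qquad \theta=\tfrac12(1+\gamma),\qquad\text{so that}\qquad
1-\theta=\theta-\gamma<2\al<\gamma<\theta<1 .$$
Let $M\ge1$ bound $|\nabla_x\eta|$. Until section 7, the constants $C$ and those
implicit in $\lesssim$ and $\approx$ depend only on $d$, $\al$ and, in case (A), on
$\omega$. Further dependence is shown by subscripts. Integrals over $\Omega$ or
$\R^d$ refer to the periodic extensions. For points $z,\tz$ of depths $h,\hh$ we
write $D=h+\hh+|x-\tx|$. We set
$$K_r(x)=r^\gamma(r+|x|)^{-d-\gamma},\qquad\text{so that}\qquad
K_r*K_R\lesssim K_{\max(r,R)} .$$

\subsection{Estimates for the Green function}

\begin{lemma}\label{green}
Let $\zeta$ be a periodic function satisfying {\rm(A)}, or {\rm(B)} with $\delta_0$
small. Let $G$ and $\mu^z$ be the Green function and the harmonic measure of
$\{y<\zeta\}$, and measure depths from $\zeta$. Then
\begin{gather}
G(z,\tz)\lesssim(h\hh)^\theta D^{-d-\gamma}\ \text{ if }|z-\tz|\ge\frac h{8M},
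\qquad\int_{|z-\tz|<h/8M}G\,d\tz\lesssim h^2,\label{G}\\
\mu^z\big(\{(\xi,\zeta(\xi)):|\xi-\tx|<\rho\}\big)\lesssim
\rho^{d}\Big(\frac{h+\rho}{\rho}\Big)^{1-\theta}K_{h+\rho}(x-\tx).\label{hm}
\end{gather}
The bounded harmonic extension of $\zeta$ differs at $z$ from $\zeta(x)$ by
$O(h^\theta)$.
\end{lemma}

Proof: Let $w\ge0$ be harmonic in the part of the domain inside a ball $B(z_0,R)$
centered on the boundary, and zero on the boundary there. Then
$$w(z)\lesssim(|z-z_0|/R)^\theta\sup w .$$
For radii below a fixed $R_1$, the complement of the domain contains a circular
cone with vertex $z_0$ that is as close to a half-space as we wish. The positive
homogeneous harmonic function outside such a cone has degree larger than $\theta$,
and it serves as a barrier. For radii above $1$ we use instead that the domain
lies in a half-space. The radii in between only affect the constant.

If $|z-\tz|\ge h/8M$ then $|z-\tz|\approx D$ and $G\lesssim D^{1-d}$. For $d=1$
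this follows by comparison with the complement of a vertical ray. Applying the
decay estimate in each variable gives the first part of \eqref{G}. The second
part follows from the first and the maximum principle.

In a Lipschitz domain, the harmonic measure of a surface ball of radius $\rho$,
seen from a pole at distance at least $C\rho$, is at most $C\rho^{d-1}G(z,\tz)$,
where $\tz$ lies at depth $\rho$ below the ball \cite{CFMS}. This gives
\eqref{hm}, which is trivial for closer poles. Finally
$\mu^z(\{|\tx-x|>R\})\lesssim(h/R)^\theta$ by the decay estimate, and $\zeta$ is
bounded and Lipschitz. This gives the last claim. q.e.d.

\subsection{Estimates for the velocity}

Let $Q_r(x)=\{\tz:|\tx-x|<r,\ 0<\hh<r\}$ and $u_r(x)=u(x,\eta(x)-r)$. We measure
the oscillation of $u$ at scale $r$ by
$$e_r(x)=r^{-d-1}\int_{Q_r(x)}\hh^2|\nabla u|^2d\tz,\qquad
\E_r=|g|r^\gamma+\sum_{R=2^jr,\ j\ge0}\Big(\frac rR\Big)^\gamma K_R*e_R .$$
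These are finite, because interior estimates give
$\int_{Q_r}\hh^2|\nabla u|^2\lesssim\int_{Q_{2r}}|u|^2$. Fubini's theorem shows that
\begin{gather}
K_R*e_r(x)\approx\frac1r\int_{\hh<r}\hh^2|\nabla u|^2K_R(x-\tx)\,d\tz
\qquad(r\lesssim R),\label{fub}\\
\E_r(x)\approx|g|r^\gamma+\int_\Omega\frac{\hh^2|\nabla u|^2\,r^\gamma\,d\tz}
{(r+\hh)(r+\hh+|x-\tx|)^{d+\gamma}} .\label{fub2}
\end{gather}
Thus $\E_r(x)$ changes by a bounded factor when $x$ moves by $O(r)$ or $r$ is
doubled. Also $e_r\lesssim\E_r$, and $\E_R\lesssim(R/r)^\gamma\E_r$ for $R\ge r$.

Let $\ell$ be the first order Taylor polynomial of $\phi$ at $(x,\eta(x)-r)$. Then
\begin{equation}\label{hardy}
r^{-d-1}\!\int_{Q_r(x)}|u-u_r(x)|^2
+r^{-d-2}\!\int_{|\tx-x|<r}|\psi-\ell(\tx,\eta(\tx))|^2\,d\tx\lesssim e_{4r}(x).
\end{equation}
Indeed, Hardy's inequality on vertical segments gives
$\int_0^r|u-u_r|^2dh\le4\int_0^rh^2|\partial_yu|^2dh$, and interior estimates give
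$r^2|\nabla u|^2\lesssim e_{4r}(x)$ at depth $r$ over the ball $|\tx-x|<r$. The
bound for $\psi$ then follows by integrating $\partial_y(\phi-\ell)$ from depth $r$
to the surface.

\section{Estimates for a regularized pressure}

At this stage we have no estimate for $p$, so we work with a substitute. Let
$k\ge0$ be a smooth even function of integral one, supported in the unit ball,
and let $k_\rho=\rho^{-d}k(\cdot/\rho)$. Put $\eta^\rho=k_\rho*\eta$ and
$\psi^\rho=k_\rho*\psi$. We take $\rho$ so small, or in case (B) $\delta_0$ so
small, that $|\eta^\rho-\eta|\le\rho/10$. Let $\Phi=\Phi^\rho$ be the bounded
harmonic function in $\{y<\eta^\rho\}$ with boundary values $\psi^\rho$, and let
$$\pi^\rho=-\Phi_t-\tfrac12|\nabla\Phi|^2 .$$
The functions $\eta^\rho,\psi^\rho$ are Lipschitz in $t$ with values in every $C^m$.
Hence $\Phi$ and its space derivatives are Lipschitz in $t$, and $\pi^\rho$ is
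bounded. Define
\begin{equation}\label{Pi}
\Pi_\rho(z)=|g|h^\theta+h^\theta\int_\Omega
\frac{\hh^2|\nabla u|^2}{(\hh+\rho)^{2-\theta}}\,\frac{d\tz}{D^{d+\gamma}} .
\end{equation}

\begin{lemma}\label{reg}
There is an absolute constant $A$ such that for $4\rho\le h\le1$ and $j=0,1,2$,
\begin{gather}
h^{2j}|\nabla^j(\nabla\Phi-u)|^2\lesssim(\rho/h)^\theta K_h*e_{Ah}(x)
\lesssim(\rho/h)^\theta\E_h(x),\label{app}\\
|\pi^\rho-g\eta(x)|+h|\nabla\pi^\rho|+h^2|\nabla^2\pi^\rho|\lesssim\Pi_\rho(z)
\quad\text{for a.e. }t.\label{pres}
\end{gather}
Moreover $\Phi^\rho\to\phi$ locally uniformly in the fluid as $\rho\to0$.
\end{lemma}

Proof: Let $\phi^\sharp(z)=(\phi+\rho\,\partial_y\phi)(z-\rho\ee)$. This function
is harmonic near $\{y\le\eta^\rho\}$, and the operation $\sharp$ fixes affine
functions. Let $W=\Phi-\phi^\sharp$ and $w(x)=W(x,\eta^\rho(x))$. Fix $x_0$, and
take $\ell$ as in \eqref{hardy} for the point $x_0$ and the scale $\rho$. Since $k$
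is even,
$$w=k_\rho*\big(\psi-\ell(\cdot,\eta)\big)-(\phi-\ell)^\sharp(\cdot,\eta^\rho).$$
By \eqref{hardy}, interior estimates and $|\nabla_x^j\eta^\rho|\lesssim\rho^{1-j}$
for $j\ge1$, we get $|\nabla_x^jw(x_0)|^2\lesssim\rho^{2-2j}e_{4\rho}(x_0)$ for
$j\le4$.

Write $\bar h=\rho+\eta^\rho(x)-y$. We apply Lemma \ref{green} to $\eta^\rho$.
Jensen's inequality $W(z)^2\le\int w^2d\mu^z$, together with \eqref{hm}, gives the
case $j=0$ of
\begin{equation}\label{W}
\bar h^{2j}|\nabla^jW(z)|^2\lesssim\rho^2(\bar h/\rho)^{1-\theta}
K_{\bar h}*e_{A\rho}(x),\qquad j\le3 .
\end{equation}
The other cases follow from interior estimates and, for $\bar h\lesssim\rho$, from
boundary Schauder estimates at scale $\rho$. By \eqref{fub},
$K_h*e_{A\rho}\lesssim(h/\rho)K_h*e_{Ah}$. By Taylor's formula, the contribution
of $\phi^\sharp-\phi$ to \eqref{app} is $O((\rho/h)^4e_{4h})$. This proves
\eqref{app}, and in the same way the convergence of $\Phi^\rho$.

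We turn to the boundary values of $\pi^\rho$. Fix $(x_0,t)$ and let
$c=\nabla\Phi(x_0,\eta^\rho(x_0))$. At that point the chain rule gives
$$\nabla_x\psi^\rho=c'+c_y\nabla_x\eta^\rho,\qquad
\Phi_t=\psi^\rho_t-c_y\eta^\rho_t .$$
If we convolve \eqref{dyn} with $k_\rho$, the transport term therefore vanishes at
$x_0$, and we obtain
$$\pi^\rho(x_0,\eta^\rho(x_0))=g\eta^\rho(x_0)-\langle\B_c,k_\rho(x_0-\cdot)\rangle .$$
By \eqref{W}, $|c-u_\rho(x_0)|^2\lesssim K_\rho*e_{A\rho}(x_0)$. So \eqref{fluxes} and
\eqref{hardy} yield
\begin{equation}\label{bdry}
|\pi^\rho-g\eta^\rho|\lesssim K_\rho*e_{A\rho}\qquad\text{on }\{y=\eta^\rho\}.
\end{equation}

Inside the domain $-\Delta\pi^\rho=|\nabla^2\Phi|^2$. Being bounded, $\pi^\rho$ is the
harmonic extension of its boundary values plus the Green potential of
$|\nabla^2\Phi|^2\le2|\nabla^2W|^2+2|\nabla^2\phi^\sharp|^2$. Let $2\rho\le h\le2$ and put
$$P=(h/\rho)^{1-\theta}K_h*e_{A\rho}(x).$$
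Then $P\lesssim\Pi_\rho(z)$ by \eqref{fub}. There are four contributions.

The extension of $g\eta^\rho$ is $g\eta(x)+O(|g|h^\theta)$. The extension of the
error in \eqref{bdry} is $O(P)$, by \eqref{hm}. For the potential of
$|\nabla^2W|^2$, the ball $|z-\tz|<h/8M$ contributes $O(P)$ by \eqref{G} and
\eqref{W}. Outside that ball, let $s\ge\rho$ be the value of $\bar h$ at $\tz$. The
same two bounds give at most a constant times
$$h^\theta\rho^{1+\theta}\int_\rho^\infty\frac{ds}{s^3}\int
\frac{K_s*e_{A\rho}(\tx)\,d\tx}{(h+s+|x-\tx|)^{d+\gamma}}
\lesssim h^\theta\rho^{\theta-1}\int\frac{e_{A\rho}(\tx)\,d\tx}{(h+|x-\tx|)^{d+\gamma}}=P .$$
Finally, by \eqref{G} and the mean value inequality, the potential of
$|\nabla^2\phi^\sharp|^2$ is at most
$Ch^\theta\int_{\hh>\rho/4}\hh^\theta|\nabla u|^2D^{-d-\gamma}d\tz\lesssim\Pi_\rho(z)$.

This bounds the first term in \eqref{pres}. We also have
$h^2|\nabla^2\Phi|^2+h^4|\nabla^3\Phi|^2\lesssim\Pi_\rho(z)$, by \eqref{W} and the mean
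value inequality. So the other two terms are bounded by interior estimates for
Poisson's equation. q.e.d.

\section{A local virial inequality}

Let $B_s$ denote balls of $\R^d$ centered at the origin. Fix
$b\in C_c^\infty(B_1)$ with $0\le b\le1$ and $b=1$ on $B_{1/2}$. For a function $f$
on $B_1$, let $f^\perp$ be $f$ minus its orthogonal projection on the affine
functions in $L^2(b\,dx)$. Consider the functions in $C_c^\infty(B_1)$ whose
integral against every affine function vanishes, and fix a sequence $(f_i)$ that
is $C^1$-dense among them. Fix also a smooth cutoff $\beta(h)$, equal to $1$ near
$h=0$ and to $0$ for $h\ge1$.

\subsection{An inequality at fixed time}

\begin{lemma}\label{static}
There is $C_0=C_0(d,M)$ with the following property. For each $0<\la<1/8$ there
are $C_1$, $m$ and $\delta>0$ such that, if $|\nabla_x\eta|\le M$ and the
oscillation of $\nabla_x\eta$ on $B_2$ is at most $\delta$, then every $\phi$
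harmonic in $Q_2=Q_2(0)$ with $u=\nabla\phi\in L^2(Q_2)$ satisfies
\begin{equation}\label{stat}
e_\la(0)\le C_0\la^2\int_{Q_2}|u|^2+C_1\V+m\sum_{i\le m}n_i^2 ,
\end{equation}
where $\V=\langle\N_0,b\psi^\perp\rangle$ and $n_i=\langle\N_0,f_i\rangle$.
\end{lemma}

Proof: The constants $C_0$ and $C_1$ are chosen below. Suppose that \eqref{stat}
fails for $(\eta_j,\phi_j)$ with $m=j$ and $\delta=1/j$. We normalize so that
$\eta_j(0)=0$, $\int_{Q_2}|u_j|^2=1$ and $\phi_j$ has zero mean on $Q_2$. Along a
subsequence, $\eta_j$ converges in $W^{1,\infty}(B_2)$ to a linear function. In the
coordinates $(x,h)$, the functions $\phi_j$ converge weakly in $H^1$ and strongly
in $L^2$, and their traces converge in $L^2$. The limit $\phi$ is harmonic below a
plane, and the convergence is smooth away from that plane. Thus
$|u_j|^2dz\rightharpoonup|u|^2dz+\nu$ over $B_{3/2}\times\{h<3/2\}$, where $\nu\ge0$ is
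carried by the plane.

Both $e_\la$ and $\V$ are bounded along the sequence. Since \eqref{stat} fails,
each $n_i$ tends to zero. So the Neumann datum of $\phi$ is an affine function on
$B_1$, and its coefficients are bounded by $C(d,M)$. Regularity for the Neumann
problem in a half-space gives $|\nabla u|\le C$ on $Q_{1/2}$. For small $s$, interior
estimates give
$$\int_{Q_\la\cap\{h<s\}}h^2|\nabla u_j|^2\le C\int_{Q_{1/4}\cap\{h<2s\}}|u_j|^2 .$$
Letting $j\to\infty$ and then $s\to0$, we find
\begin{equation}\label{lim}
\limsup_je_\la(0)\le C'\la^2+C'\la^{-d-1}\int b\,d\nu,\qquad C'=C'(d,M).
\end{equation}

Next write $\psi_j^\perp=\psi_j-\ell_j$, with $\ell_j(x)$ affine. Then
$$\V_j=\int b\beta|u_j|^2+\int u_j\cdot\big[(\phi_j-\ell_j)\nabla(b\beta)
-b\beta\nabla\ell_j\big].$$
The bracket converges strongly in $L^2$. Therefore $\V_j\to\int b\,d\nu+\V$, where
$\V$ is computed for $\phi$. But $\V=0$, because the Neumann datum of $\phi$ is
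affine and $b\psi^\perp$ annihilates affine functions. With $C_0=C'+1$ and
$C_1=C'\la^{-d-1}$, \eqref{lim} contradicts the failure of \eqref{stat}. q.e.d.

\subsection{The inequality in a moving frame}

We now show that the last two terms in \eqref{stat} are, up to small errors, the
derivative of a small quantity.

\begin{prop}\label{key}
Let $0<\la<1/8$ and $0<\ep<1$. In case {\rm(A)} there is
$r_0=r_0(d,\al,\omega,\la,\ep)\le1/8$ for which the following holds. In case
{\rm(B)} it holds with $r_0=1/8$, provided $\delta_0$ is small in terms of
$d,\al,\la,\ep$. For each $r\le r_0$ there are periodic Lipschitz functions
$c(x,t)\in\R^{d+1}$ and $J(x,t)\in\R$ such that, almost everywhere,
\begin{gather}
e_{\la r}\le C\la^2\E_r+(\partial_t+c'\cdot\nabla_x)J,\label{keyin}\\
|J|\le\ep r\,\E_r^{1/2},\qquad|c-u_r|+r|\nabla_xc|\le C\E_r^{1/2}.\label{keyb}
\end{gather}
The constant $C$ does not depend on $\la$, $\ep$ or $r$.
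\end{prop}

Proof: Let $C_1,m$ be given by Lemma \ref{static}. Let $\delta$ bound the
oscillation of $\nabla_x\eta$ on balls of radius $8r$. We shall choose first a small
$\sigma$ and then $\delta$, which is possible by (A) or (B). Put $\rho=\sigma r$ and
$$U(x,h,t)=\nabla\Phi^\rho(x,\eta^\rho(x,t)-h,t),\qquad c(x,t)=U(x,r,t).$$
The second bound in \eqref{keyb} follows from \eqref{app}.

We divide $z$, $t$, $\eta$ and $\phi$ by $r$. Then $r=1$, $\rho=\sigma$ and $u$ is
unchanged, while $g$ is replaced by $gr$. Fix a center $x_0$, write
$\E=\E_r(x_0)$, and translate $b$, $f_i$ and $\perp$ to $x_0$. The new gravity is at
most $\E$ in absolute value. By \eqref{hardy},
\begin{equation}\label{en}
\int_{Q_2(x_0)}|u-c|^2\lesssim\E,\qquad c=c(x_0,t).
\end{equation}
Let $\Dt=\partial_t+c'(x_0,t)\cdot\nabla_{x_0}$. When $\Dt$ is applied to an integral
centered at $x_0$, translation invariance makes it act on the unknowns as
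$\partial_t+c'\cdot\nabla_x$, with $c'$ frozen. We use the same symbol for that
operator.

\emph{The acceleration.} Let $|x-x_0|\le1$ and $5\sigma\le h\le1$. By \eqref{fub2} and
\eqref{Pi}, the right sides of \eqref{app} and \eqref{pres} are at most
$C_\sigma\E$ at the corresponding points. Hence
$$|U-c|+|\nabla^2\Phi|\le C_\sigma\E^{1/2},\qquad|\nabla\pi^\rho|\le C_\sigma\E .$$
By \eqref{kin} and \eqref{en}, the function $\Dt\eta^\rho-c_y=k_\rho*\N_c$ and its
gradient are $O(C_\sigma\E^{1/2})$. The definition of $\pi^\rho$ gives
$$\Dt U=-\nabla\pi^\rho+\big[(c'-U')\cdot\nabla_x+(\Dt\eta^\rho-U_y)\partial_y\big]\nabla\Phi .$$
Consequently
\begin{equation}\label{acc}
|\Dt U|+|\Dt c|\le C_\sigma\E,\qquad|\Dt\nabla_x\eta^\rho|\le C_\sigma\E^{1/2}.
\end{equation}

\emph{The term $\V$.} Let $\V$ and $n_i$ be the quantities of Lemma \ref{static} for
the harmonic function $\phi-c\cdot z$. Thus
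$$\V=\langle\N_c,b(\psi-c_y\eta)^\perp\rangle,\qquad n_i=\langle\N_c,f_i\rangle .$$
Define
$$I(x_0,t)=\int b\,\eta^\perp(\psi-c_y\eta)^\perp dx .$$
Here $\psi-c_y\eta$ is Alinhac's good unknown, as used in \cite{ABZ}. Affine
functions are annihilated by $\perp$. So \eqref{kin}, \eqref{dyn} and the product
rule of section 2 give the exact identity
$$\Dt I=\V+\langle\B_c,b\eta^\perp\rangle-(g+\Dt c_y)\int b(\eta^\perp)^2dx .$$
The Lipschitz norm of $b\eta^\perp$ is $O(\delta)$. By \eqref{fluxes}, \eqref{en},
\eqref{acc} and the trace inequality,
\begin{equation}\label{I}
|I|\lesssim\delta\E^{1/2},\qquad|\Dt I-\V|\le C_\sigma\delta\E .
\end{equation}

\emph{The terms $n_i$.} Let $a_i=\int f_i\eta\,dx$. Then $|a_i|\le C_i\delta$, and
$\Dt a_i=n_i$ by \eqref{kin}. Taking $F=f_i\beta(h)$ in \eqref{fluxes}, we have
$$n_i=\int\!\!\int_0^1\big(u(x,\eta-h)-c\big)\cdot F_i(\nabla_x\eta)\,dh\,dx,\qquad
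F_i(q)=(\beta\nabla_xf_i+f_i\beta'q,\,-f_i\beta').$$
We approximate this by
$$\tilde n_i=\int\!\!\int_{5\sigma}^1(U-c)\cdot F_i(\nabla_x\eta^\rho)\,dh\,dx .$$
By \eqref{acc}, $|\Dt\tilde n_i|\le C_{i,\sigma}\E$. We claim that
\begin{equation}\label{ni}
|n_i-\tilde n_i|\le C_i(\sigma^{\theta/2}+C_\sigma\delta)\E^{1/2}.
\end{equation}
The layer $h<5\sigma$ contributes $C_i\sigma^{1/2}\E^{1/2}$, by \eqref{en}. Replacing
$\eta$ by $\eta^\rho$ costs $C_{i,\sigma}\delta\E^{1/2}$. Finally, \eqref{fub} gives
$\int_{|x-x_0|<1}K_h*e_{Ah}\,dx\lesssim\E/h$. So, by \eqref{app}, replacing $u$ by
$\nabla\Phi$ costs at most
$$C_i\E^{1/2}\int_0^2\sigma^{\theta/2}h^{-(1+\theta)/2}dh\le C_i\sigma^{\theta/2}\E^{1/2}.$$
This proves \eqref{ni}.

Now put $J=C_1I+m\sum_{i\le m}a_i\tilde n_i$. From \eqref{I} and \eqref{ni},
$$|J|\le C_{\la,\sigma}\delta\,\E^{1/2},\qquad
\Big|\Dt J-C_1\V-m\sum_{i\le m}n_i^2\Big|\le(C_\la\sigma^{\theta/2}+C_{\la,\sigma}\delta)\E .$$
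We choose $\sigma$ and then $\delta$ so that the first bound is at most
$\ep\E^{1/2}$, the second is at most $\la^2\E$, and Lemma \ref{static} applies. That
lemma and \eqref{en} give \eqref{keyin}. Returning to the original variables
multiplies $J$ by $r$. q.e.d.

\section{A priori estimates for the velocity}

The purpose of this section is the following bound.

\begin{prop}\label{holder}
Under the hypotheses of Theorem \ref{main}, $|\nabla u|\le L_0h^{\al-1}$ for all
$t\in[0,T]$, where $L_0$ depends only on $d,\al,\omega,g,T$ and $E_0$.
\end{prop}

We use Proposition \ref{key} with $\ep=\la^7$, where $\la$ is a small power of $2$.
It will be fixed at the end in terms of the constants $C$ alone. This choice
determines $r_0$, and in case (B) it determines $\delta_0$.

\subsection{Estimates in the mean along a trajectory}

Let $r\le\la r_0$, $L^2\ge|g|$, $L>0$ and
$$\tau=\la r^{1-\al}/L .$$
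Let $\mathcal I\subset[0,T]$ be an interval of length $4\tau$, and let $\mathcal I'$ be
its middle half. Assume that
\begin{equation}\label{boot}
|\nabla u|\le2Lh^{\al-1}\qquad\text{for }h\ge r/4,\ t\in\mathcal I .
\end{equation}
Nothing is assumed at smaller depths. Let $X(t)$ solve
$\frac{d}{dt}X=(u_r)'(X,t)$, the right side being the horizontal part of $u_r$.

\begin{lemma}\label{mean}
If $\la$ is small enough, then for all $s=2^{-j}r$, $j\ge0$,
$$\int_{\mathcal I'}K_r*e_s(X(t),t)\,dt\lesssim\la L^2s^{2\al}\tau,\qquad
\int_{\mathcal I'}\E_r(X(t),t)\,dt\lesssim L^2r^{2\al}\tau .$$
\end{lemma}

Proof: Let $\vartheta(t)$ be a cutoff supported in $\mathcal I$, equal to $1$ on
$\mathcal I'$, with $|\vartheta'|\lesssim1/\tau$. All scales in this proof belong to
$2^{\mathbb Z}r$. Put
$$w_R=\vartheta(t)^2K_R(x-X(t)),\qquad
Y(s)=\sup_{R\ge\max(r,s)}\iint w_Re_s\,dx\,dt,$$
$$Z=\max_{2^{-n}r\le s\le r}s^{-2\al}Y(s).$$
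For each $n$, $Z$ is finite because the energy is finite.

For $s>r$ we split $e_s$ into depths smaller and larger than $r$. Using
\eqref{fub} for the first part and \eqref{boot} for the second, we get
$Y(s)\lesssim Y(r)+L^2s^{2\al}\tau$. Hence $Y(s)\lesssim s^{2\al}(Z+L^2\tau)$ for all
$s\ge2^{-n}r$. Since $K_R*K_{R'}\lesssim K_{\max(R,R')}$ and $2\al<\gamma$, we obtain
for $R\ge r$ and $2^{-n}r\le s\le1$
\begin{equation}\label{tail}
\iint w_R\E_s\lesssim|g|s^\gamma\tau+\sum_{R'\ge s}\Big(\frac s{R'}\Big)^\gamma Y(R')
\lesssim s^{2\al}(Z+L^2\tau).
\end{equation}

Now let $2^{-n}r\le\la s\le r$. We apply Proposition \ref{key} at the scale
$s\le r_0$ and integrate \eqref{keyin} against $w_R$, $R\ge r$. To integrate by
parts we need to compare $c$ with $u_r(X)$. First, $|c-u_s(x)|\lesssim\E_s^{1/2}$.
Second, \eqref{boot} gives $|u_r(x)-u_r(X)|\lesssim L(r+|x-X|)^\al$. Third, if $s\le r$
then interior estimates give
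$$|u_s(x)-u_r(x)|\lesssim\sum_{s\le R'\le r}\E_{R'}^{1/2}\lesssim\frac rs\,\E_s^{1/2},$$
while if $s>r$ the same difference is $O(Ls^\al)$ by \eqref{boot}. As $s\le r/\la$ and
$Lr^{\al-1}\le1/\tau$, these bounds give
$$\frac{|c-u_r(X)|}{r+|x-X|}\lesssim\frac1\la\Big(\frac{\E_s^{1/2}}s+\frac1\tau\Big).$$
We have $|\nabla K_R(x)|\lesssim K_R(x)/(r+|x|)$ and $|\di_xc'|\lesssim\E_s^{1/2}/s$. Therefore
$$|\partial_tw_R+\di_x(c'w_R)|\lesssim\frac1\la K_R(x-X)
\Big(\frac{\vartheta^2\E_s^{1/2}}s+\frac\vartheta\tau\Big).$$
Using $|J|\le\la^7s\E_s^{1/2}$ and Young's inequality, we conclude that
$$\iint w_Re_{\la s}\lesssim\la^2\iint w_R\E_s+\la^6\frac{s^2}\tau .$$
The definition of $\tau$ and $s\le r/\la$ give $s^2/\tau\le\la^{-4}s^{2\al}L^2\tau$. With
\eqref{tail} we arrive at
$$Y(\la s)\lesssim\la^2s^{2\al}(Z+L^2\tau),\qquad\text{so}\qquad
Z\le C\la^{2-2\al}(Z+L^2\tau).$$
For small $\la$ this yields $Z\lesssim\la L^2\tau$ for every $n$, which is the first
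claim. The second follows from \eqref{tail}, because $\E_r$ varies by a bounded
factor on balls of radius $r$. q.e.d.

\subsection{The variation of $\nabla u$ along the trajectory}

We keep the same setting. Suppose that $z_0=(x_0,y_0)$ has depth $r/4$ at a time
$t_0\in\mathcal I$, and that $X(t_0)=x_0$. Let
$$\zeta(t)=\big(X(t),\ \eta^{r/4}(X(t),t)-h_1\big),$$
where the constant $h_1$ is chosen so that $\zeta(t_0)=z_0$. The depth of $\zeta(t)$
stays between $r/5$ and $r/3$, and so
$r^2|\nabla u(\zeta(t),t)|^2\lesssim K_r*e_r(X(t),t)$. By Lemma \ref{mean} there is
$t_1\in\mathcal I'$ with
\begin{equation}\label{good}
|\nabla u(\zeta(t_1),t_1)|\lesssim\la^{1/2}Lr^{\al-1}.
\end{equation}

Let $\rho\le r/20$. Equation \eqref{kin} with $c=u_r(X)$, together with \eqref{hardy}
and \eqref{app}, shows that $|\dot\zeta-\nabla\Phi^\rho(\zeta)|\lesssim\E_r(X)^{1/2}$. Moreover
$$\frac d{dt}\nabla^2\Phi(\zeta(t),t)=-\nabla^2\pi^\rho-(\nabla^2\Phi)^2
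+\big((\dot\zeta-\nabla\Phi)\cdot\nabla\big)\nabla^2\Phi .$$
By Lemma \ref{reg} this is $O(r^{-2}(\Pi_\rho(\zeta)+\E_r(X)))$. In \eqref{Pi} we use
$\hh^2(\hh+\rho)^{\theta-2}\le\hh^\theta$ and split the depths $\hh<r$ dyadically. Then
\eqref{fub} and \eqref{fub2} give, uniformly in $\rho$,
\begin{equation}\label{Lam}
\Pi_\rho(\zeta)+\E_r(X)\lesssim\Lambda(t):=\E_r(X)+
\sum_{s=2^{-j}r,\ j\ge0}\Big(\frac rs\Big)^{1-\theta}K_r*e_s(X).
\end{equation}
Letting $\rho\to0$ and using \eqref{good}, we obtain
\begin{equation}\label{var}
|\nabla u(z_0,t_0)|\lesssim\la^{1/2}Lr^{\al-1}+r^{-2}\Big|\int_{t_0}^{t_1}\Lambda(t)\,dt\Big| .
\end{equation}

If $t_0\in\mathcal I'$, the last integral is $O(L^2r^{2\al}\tau)$, by Lemma \ref{mean} and
$1-\theta<2\al$. The same is true for any $t_0\in\mathcal I$ if \eqref{boot} holds at
all depths, since then $\Lambda\lesssim L^2r^{2\al}$ pointwise. As
$r^{-2}L^2r^{2\al}\tau=\la Lr^{\al-1}$, in both cases the right side of \eqref{var} is
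$O(\la^{1/2}Lr^{\al-1})$. We now fix $\la$ so small that in both cases
\begin{equation}\label{improve}
(r/4)^{1-\al}|\nabla u(z_0,t_0)|\le L/4 .
\end{equation}

\subsection{Proof of Proposition \ref{holder}}

For $h\ge\la r_0/4$ the estimate follows from the energy bound, interior
estimates and the exponential decay of $u$. For the same reasons the quantity
$$N=\sup\big\{\min(t,T-t)\,h^{1-\al}|\nabla u(z,t)|:\ h\ge h_*,\ 0<t<T\big\}$$
is finite for every $h_*>0$. Suppose that $N>0$. Choose $(z_0,t_0)$, of depth
$h_0\ge h_*$, where the expression is at least $N/2$. Put $r=4h_0$ and
$L=N/\min(t_0,T-t_0)$.

If $r>\la r_0$, or $L^2<|g|$, or $N<4$, then $N$ is bounded by an admissible
constant. Otherwise $2\tau\le\frac12\min(t_0,T-t_0)$, and \eqref{boot} holds on
$\mathcal I=[t_0-2\tau,t_0+2\tau]$. Then \eqref{improve} contradicts the choice of
$(z_0,t_0)$. So $N$ is bounded independently of $h_*$.

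It remains to reach the ends of the time interval. For $T/2<t_*<T$ let $L$ be the
supremum of $h^{1-\al}|\nabla u|$ over all depths and all $t\in[T/4,t_*]$. We now
know that $L$ is finite. Choose $(z_0,t_0)$ where the value is at least $L/2$, and
define $r$ as before. If $t_0\le T/2$, or $r>\la r_0$, or $L^2<|g|$, or $L\le16/T$,
then $L$ is bounded by an admissible constant. Otherwise \eqref{boot} holds at all
depths on $\mathcal I=[t_0-4\tau,t_0]\subset[T/4,t_*]$, and \eqref{improve} is again a
contradiction. The bound extends to $t=T$ by interior continuity. The symmetry
$(t,u)\mapsto(T-t,-u)$ takes care of $[0,T/4]$. q.e.d.

\section{The pressure, the energy and uniqueness}

Constants may now also depend on $g$, $T$ and, for the moment, on $E_0$.
Integrals are taken over one period. Proposition \ref{holder} gives the
$C^\al$ bound of Theorem \ref{main} with such a constant. Together with interior
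continuity, it shows that $u$ is continuous up to the boundary in $(z,t)$. Then
\eqref{kin} becomes $\eta_t=v-u'\cdot\nabla_x\eta$ almost everywhere on $\Gamma$. Hence
$\eta$ is Lipschitz in $(x,t)$, and
\begin{equation}\label{mat}
|(\partial_t+u\cdot\nabla)h|\le Ch^\al\qquad\text{for }h\le1 .
\end{equation}

\subsection{The pressure and the energy}

Proposition \ref{holder} and \eqref{Pi} give $\Pi_\rho\le Ch^{2\al}$ for $h\le1$,
uniformly in $\rho$. At larger depths $\pi^\rho$ is uniformly bounded, because it is
bounded and periodic and its Laplacian decays exponentially, uniformly in $\rho$.
We let $\rho\to0$ in \eqref{pres}. It follows that
$$P=-\phi_t-\tfrac12|u|^2-gy$$
is a function in the fluid, that $|P|\le Ch^{2\al}$ for $h\le1$, and that $P+gy$ is
bounded. In particular $u$ is locally Lipschitz in $t$ inside the fluid. There it
satisfies Euler's equation with pressure $P$, and also
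$$\partial_t\big(\tfrac12|u|^2+gy\big)+\di\big((\tfrac12|u|^2+gy+P)u\big)=0 .$$

We multiply these equations by $1-\beta(h/s)$ and let $s\to0$. By \eqref{mat} and the
bound on $P$, the terms containing $\beta'$ are $O(s^\al)$. Therefore
$(\chi,u,\chi P)$ solves \eqref{euler}, so $p=\chi P$. In the same way the energy
identity holds in the whole space with a factor $\chi$. Its flux vanishes as
$y\to-\infty$, and the energy is continuous in $t$. This proves (ii).

For almost every $t$, the function $P$ is superharmonic and vanishes on $\Gamma(t)$,
and $P+gy$ is bounded. If $\eta^e$ is the bounded harmonic extension of $\eta$, the
maximum principle gives $P\ge g(\eta^e-y)$, and also $\eta^e-y>0$ in $\Omega(t)$. This
proves (i).

\subsection{Removing the dependence on the energy}

We use the global virial identity of \cite{AZ}. It holds for weak solutions by
Proposition \ref{eqs} and the product rule, taking $F=\phi$ and $F=y$ in
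\eqref{fluxes} with a cutoff at large depth:
$$\frac d{dt}\int\eta\psi\,dx=\int_{\Omega(t)}\big(\tfrac12|u|^2+v^2\big)-g\int\eta^2dx .$$
In this paragraph $C$ depends only on $d$ and $M$. Let
$E_*=\sup_t\int|u|^2$. Since $|\eta|\le C$, conservation of energy gives
$\int|u(t)|^2\ge E_*-C|g|$ for all $t$. The trace and Poincar\'e inequalities give
$|\int\eta\psi|\le CE_*^{1/2}$. Integrating the identity over $[0,T]$, we get
$$T(E_*-C|g|)\le CE_*^{1/2},\qquad\text{so}\qquad E_*\le C(|g|+T^{-2}).$$
We may take $E_0=E_*$ in Proposition \ref{holder}. This completes the proof of
Theorem \ref{main}.

\subsection{Uniqueness}

We use a relative energy, in the spirit of \cite{BDS,IPTT}. Extend the potential
$\bar\phi$ of the smooth solution smoothly across its free surface. Define
$\bar u=\nabla\bar\phi$ and $\bar p=-\bar\phi_t-\frac12|\bar u|^2-gy$ on the extended
domain, and let $\bar\chi$ be the characteristic function of $\{y<\bar\eta\}$. Near
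the surface $y=\bar\eta$ we have
$$-\bar p\approx y-\bar\eta,\qquad
|(\partial_t+\bar u\cdot\nabla)\bar p|\le C|y-\bar\eta|,\qquad
|\Delta\bar\phi|\le C(y-\bar\eta)_+^2 .$$
Put $w=u-\bar u$. As long as $\|\eta-\bar\eta\|_{L^\infty}$ is small,
$$\mathcal R=\frac12\int\chi|w|^2-\int(\chi-\bar\chi)\bar p\ \approx\
\int\chi|w|^2+\int(\eta-\bar\eta)^2dx .$$
In the fluid $(\partial_t+u\cdot\nabla)w=-\nabla(P-\bar p)-(w\cdot\nabla)\bar u$ and
$\di w=-\Delta\bar\phi$. We integrate by parts, which is justified by the cutoff
$1-\beta(h/s)$ as above. The two terms $\int\chi w\cdot\nabla\bar p$ cancel, and we find
$$\frac{d\mathcal R}{dt}=-\int\chi\,w\cdot(w\cdot\nabla)\bar u-\int\chi P\Delta\bar\phi
-\int(\chi-\bar\chi)(\partial_t+\bar u\cdot\nabla)\bar p\le C\mathcal R .$$
Since $\mathcal R(0)=0$, Gronwall's inequality and the continuity of $\eta$ show that
the two solutions agree on their common interval of existence. This proves (iii)
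and completes Theorem \ref{second}. q.e.d.

\end{document}
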